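\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\la}{\lambda}
\newcommand{\lm}{{\ell m}}
\newcommand{\tO}{\widetilde O}

\begin{document}

\title[Divergence of the conservative post-Newtonian series]
{The divergence of the post-Newtonian series for the conservative two-body dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At first order in the mass ratio, the conservative dynamics of a circular binary in general relativity is encoded in Detweiler's redshift invariant. Its post-Newtonian coefficients have been expected to grow geometrically, at a rate fixed by the light ring.

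We prove that the post-Newtonian series is asymptotic to the regularized redshift, but diverges at every nonzero velocity. The $n$-th root of the coefficient of $v^n$ grows, in the sense of the upper limit, exactly like $(15n/(4e\log n))^{1/6}$.

The same law holds for the effective-one-body potential and for the binding energy.
\end{abstract}

\maketitle

\section{Introduction}

Perturbations of a Schwarzschild black hole of mass $M$ are governed by the Regge--Wheeler equation. In units $G=c=2M=1$ it reads
\begin{equation}\label{RW}
\Bigl(f\frac{d}{dr}\Bigr)^2X+\Bigl(\omega^2-f\Bigl(\frac{\ell(\ell+1)}{r^2}-\frac3{r^3}\Bigr)\Bigr)X=0,
\qquad f=1-\frac1r .
\end{equation}
A small body on a circular orbit of velocity $v$ excites the frequencies $\omega=2mv^3$, $|m|\le\ell$. The regularized value $h(v)$ of the resulting metric perturbation at the body, contracted twice with the helical Killing vector, is equivalent to Detweiler's redshift invariant \cite{Det}. Through the first law of binary mechanics it determines the binding energy \cite{LBB} and the effective-one-body potential \cite{BBL} at first order in the mass ratio.

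The post-Newtonian (PN) series of $h$ has the form $\sum_nP_n(\log v)v^n$ with polynomials $P_n$. Bini and Damour \cite{BD} showed how to compute it by the method of Mano, Suzuki and Takasugi \cite{MST}. It has since been obtained beyond the twentieth PN order \cite{KOW,JSW}.

Whether PN series converge is an old question; see \cite{SLPW}, and \cite{RSPM} for a recent discussion. For a test mass the binding energy is algebraic, and its series converges up to the light ring $v^2=1/3$. The same radius has been expected for $h$, so that the coefficients would grow roughly like $3^{n/2}$ (\cite{JSW,BDG}). Simone, Leonard, Poisson and Will \cite{SLPW} proved convergence for a model of the radiated power which keeps only the Newtonian part of each multipole.

The closest work is that of Parra-Martinez and Zhou \cite{PZ}. They computed the waveform modes $\ell=m=2,\dots,5$ to 500PN order, and found numerically a finite, nonzero radius of convergence, set by a branch point of the renormalized angular momentum of \cite{MST}. These results concern radiation from a truncated model or from finitely many modes. In $h$, every multipole contributes at every integer PN order, and the sum over multipoles has to be regularized.

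Our first result is that the series of each multipole converges near $v=0$, and that the regularized sum of these series is the asymptotic expansion of $h$ (Proposition \ref{mode} and Theorem \ref{asym}).

The second and main result is that, for every complex number $L$,
\begin{equation}\label{law}
\limsup_{n\to\infty}\frac{\log n}{n}\,|P_n(L)|^{6/n}=\frac{15}{4e}
\end{equation}
(Theorem \ref{main}). Taking $L=\log v$ shows that the series diverges for every $v>0$. Taking $L=0$ shows that the non-logarithmic coefficients obey no geometric bound.

The reason is the following. For large $\ell$, the branch point seen in \cite{PZ} lies at $v^6\sim 2/(15\ell)$, and it acts like a pole with a residue of size about $\ell^{-\ell/3}$. We have to separate these very small terms from the field which is being regularized, to bound them from below, and to exclude cancellation between different multipoles.

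Several ingredients are known. The renormalized angular momentum is a monodromy exponent \cite{CLMR,Nas}. The approximate solutions of section \ref{sec:pert} are a version, with uniform bounds, of the large-$\ell$ ansatz of \cite{BD,KOW}. The estimates of section \ref{sec:proof} use progressive paths as in \cite{Olv}, and the lower bound for the residue is in the spirit of Ince's theorem that the gaps of the Mathieu equation are open.

\section{The redshift and its post-Newtonian series}

\subsection{The mode sum}
We set
\begin{gather*}
x=v^2,\quad r_0=\frac1{2x},\quad f_0=1-2x,\quad \Gamma=(1-3x)^{-1/2},\\
\la=\ell+\tfrac12,\quad \sigma=\frac{m^2}{\la^2},\quad b=\tfrac12(\ell-1)(\ell+2),\quad \Lambda=b(b+1).
\end{gather*}
We take the standard mode-sum formula \cite[(11), (12), (28)--(32)]{BD} as the definition of $h=h^R_{kk}$:
\begin{gather}
h(v)=\sum_{\ell\ge0}\Bigl(\sum_{|m|\le\ell}h_\lm(v)-B(v)\Bigr),\label{modesum}\\
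B(v)=2x(1-3x)^{3/2}\int_0^{2\pi}(f_0-x\sin^2\theta)^{-1/2}\frac{d\theta}{2\pi}.\notag
\end{gather}
The terms with $\ell=0,1$ are explicit and holomorphic at $v=0$. For $\ell\ge2$, let $X_{\rm in}$ and $X_{\rm up}$ be the solutions of \eqref{RW} with $\omega=2mv^3$ which are ingoing at the horizon and outgoing at infinity, respectively. For $m=0$ they are regular at the horizon and decaying at infinity. Let $W=f(X_{\rm in}X_{\rm up}'-X_{\rm in}'X_{\rm up})$. For $\ell+m$ even and odd, respectively,
\begin{align}
h_\lm&=-\frac{8\pi\Gamma x\,|Y_\lm|^2}{r_0W\Lambda(\Lambda^2+9m^2x^3)}
(\alpha r_0X_{\rm in}'+\beta X_{\rm in})(\alpha r_0X_{\rm up}'+\beta X_{\rm up}),\label{even}\\
h_\lm&=-\frac{8\pi\Gamma x^2f_0^2\,|\partial_\theta Y_\lm|^2}{r_0W\Lambda}
(r_0X_{\rm in}'+X_{\rm in})(r_0X_{\rm up}'+X_{\rm up}).\label{odd}
\end{align}
Here everything is evaluated at $r=r_0$, $\theta=\pi/2$, and
\begin{align*}
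\alpha&=f_0\bigl(\Lambda f_0+3x^2(b+1-m^2)\bigr),\\
\beta&=\Lambda(b+1)-\Lambda x(b+m^2+4)+3x^2(2b^2+3b+1-m^2)-6x^3(b+1-m^2).
\end{align*}
We have written the formulas in dimensionless form; for the powers of $M$ in $\beta$ see \cite[(3.2)]{KOW}.

Up to the addition of functions holomorphic at $v=0$, the first-order parts of the redshift $u^t$, the effective-one-body potential and the binding energy are (\cite[(4), (14)]{BD}, \cite{LBB})
\begin{equation}\label{obs}
\Delta U=\frac{\Gamma^3h}2,\qquad a=-\frac h2,\qquad
\mathcal E=-\frac1{12}\Bigl(3-v\frac d{dv}\Bigr)(\Gamma h).
\end{equation}

\subsection{Reduction to a Hill equation}
The substitution $r=\cosh^2(z/2)$, $X=r^{1/2}f^{-1/4}\chi$ turns \eqref{RW} into
\begin{equation}\label{Hill}
\chi''=\la^2q\chi,\qquad
\la^2q=\la^2-\frac{\omega^2r^3}{r-1}-\frac{63}{16r}-\frac1{16(r-1)} .
\end{equation}
From now on a prime on a function of $z$ means $d/dz$. With $\xi=e^{-z}$ and $\zeta=(\omega e^z/4\la)^2$ we have
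\begin{equation}\label{q}
q=q_0-\frac1{4\la^2}\Bigl(\frac{63\xi}{(1+\xi)^2}+\frac{\xi}{(1-\xi)^2}\Bigr),\qquad
q_0=1-\zeta\frac{(1+\xi)^6}{(1-\xi)^2}.
\end{equation}
The orbit is at $z_0(v)=-2\log v+\log2+O(v^2)$. There $\xi$ and $\zeta$ are holomorphic in $v$ and uniformly $O(v^2)$, and $q_0=1-\sigma x/f_0$.

Let $\psi$ and $u$ correspond to $X_{\rm in}$ and $X_{\rm up}$. Then $W=W(\psi,u):=\psi u'-\psi'u$. Since $r\,d/dr=f^{-1/2}d/dz$, both \eqref{even} and \eqref{odd} take the form
\begin{equation}\label{hlm}
h_\lm=-2\la v^2w_\lm K\,\frac{D\psi\cdot Du}{W(\psi,u)},\qquad
D\chi=d_0\chi(z_0)+d_1\la^{-1}\chi'(z_0).
\end{equation}
The weights $w_\lm\in[0,1]$ are defined in the Appendix. The functions $K,d_0,d_1$ are even in $m$ and holomorphic in a fixed disc about $v=0$. Uniformly in this disc and in $m$,
\begin{equation}\label{Kd}
\begin{array}{llll}
K=2\Gamma f_0^{-1/2}+O(\la^{-2}),& d_0=1-x-2\sigma x+O(\la^{-2}),& d_1=O(\la^{-1})&\text{(even)},\\
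K=4\Gamma xf_0^{1/2}+O(\la^{-2}),& d_0=O(\la^{-1}),& d_1=1&\text{(odd)}.
\end{array}
\end{equation}

Formula \eqref{hlm} does not depend on the normalization of $\psi$ and $u$. We continue these solutions to complex $\omega$.

The solution $\psi$ is $z^{1/2-2i\omega}$ times an even holomorphic function in $|z|<\pi$. Its Frobenius series is meromorphic in $\omega$, so near any $\omega$ we may normalize it to be holomorphic and nonzero.

For $\omega$ on the Riemann surface of the logarithm, $u=u_\omega$ is defined by
\begin{equation}\label{Jost}
X_{\rm up}\sim e^{i\omega r}(\omega r)^{i\omega}\qquad(r\to\infty,\ -\pi<\arg\omega r<2\pi).
\end{equation}
It is holomorphic in $\omega$ (\cite[Ch.~7]{Olv}). For $m<0$ and $v>0$ we take $\arg\omega=\pi$.

On the line $\Im z=\pi/2-\arg\omega$ the function $u$ decays and $\zeta<0$. Hence $\Re q>0$ on this line when $\Re z$ exceeds an absolute constant. There $(\Re\bar uu')'=|u'|^2+\la^2|u|^2\Re q>0$, and therefore
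\begin{equation}\label{decay}
\Re(\bar uu')<0 .
\end{equation}
For $\omega=0$ the same holds on the real axis.

\subsection{Monodromy and logarithms}
We identify solutions on $\Re z>0$ with their Cauchy data at a fixed point, and set $(T\chi)(z)=-\chi(z+2\pi i)$. This is the monodromy of \eqref{RW} along a large circle. It is entire in $\omega^2$, $\det T=1$, and $u_{\omega e^{2\pi i}}=Tu_\omega$ by \eqref{Jost}.

At $\omega=0$, $X_{\rm in}=r^3\,{}_2F_1(2-\ell,\ell+3;5;r)$ is a polynomial of degree $\ell+1$, and $X_{\rm up}$ is $r^{-\ell}$ times a power series in $1/r$. Thus $T=1$ there. For small $\omega$ we can write $T=e^{2\pi iS}$ with $S=O(\omega^2)$ holomorphic and traceless.

Let $L$ be an independent variable and put $\tau=L-\log v$. We define $H_\lm(v,L)$ by making the replacement
\begin{equation}\label{twist}
(\psi,u)\longmapsto(e^{-2\tau S}\psi,\ e^{\tau S}u)
\end{equation}
in \eqref{hlm}. Then $H_\lm(v,\log v)=h_\lm(v)$.

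When $v$ goes once around $0$, we have $\tau\mapsto\tau-2\pi i$, $u\mapsto T^3u$ and $z_0\mapsto z_0-4\pi i$. Both solutions in \eqref{twist} are thus multiplied by $T^2$, while $D\mapsto DT^{-2}$. Hence $H_\lm$ is single-valued in $v$.

\begin{prop}\label{mode}
The PN series of $h_\lm$ converges to $h_\lm$ for small $v>0$. With $\log v$ replaced by $L$, it is the Taylor series of $H_\lm(v,L)$ at $v=0$. The radius of convergence of the latter is bounded below when $L$ is bounded.
\end{prop}
\begin{proof}
The case $m=0$ is clear. Let $m\ne0$. The functional $D^\flat=De^{2S\log v}$ and the vector $u^\flat=e^{-3S\log v}u$ are single-valued near $v=0$.

They grow at most like a power of $1/|v|$. Indeed, $q$ is bounded for $\Re z\ge1$, $|\omega r|\le1$, and $X_{\rm up}$ and $r\,dX_{\rm up}/dr$ stay bounded at $|\omega r|=1$ as $\omega\to0$, so Gronwall's inequality applies. Hence $D^\flat$ and $u^\flat$ are meromorphic at $0$.

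Write $u^\flat=v^{-k}(u_*+O(v))$, where $u_*\neq0$ solves the equation with $\omega=0$. Letting $v\to+0$ in \eqref{decay} shows that $u_*$ is bounded on a horizontal half-line. It is therefore the decaying solution, and $W(\psi,u_*)\ne0$ at $\omega=0$. Now
\[
H_\lm=-2\la v^2w_\lm K\,
\frac{(D^\flat e^{-2LS}\psi)(D^\flat e^{LS}u^\flat)}{W(\psi,e^{3LS}u^\flat)},\qquad S=O(v^6).
\]
This is an integer power of $v$ times a holomorphic function of $(v,v^6L)$ near $(0,0)$. Putting $L=\log v$ gives a convergent expansion of $h_\lm$ in powers and logarithms, and such an expansion is unique. It has no negative powers, since the PN series starts at Newtonian order (\cite[(36), (37)]{BD}).
\end{proof}

Let $[v^n]$ denote the Taylor coefficient, and put $H_\lm=h_\lm$ for $\ell=0,1$. The PN coefficients of $h$, as computed in \cite{BD,KOW}, are
\begin{equation}\label{Pn}
P_n(L)=\sum_{\ell\ge0}[v^n]\Bigl(\sum_mH_\lm(v,L)-B(v)\Bigr).
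\end{equation}
We shall see that this sum converges.

\section{Perturbation for large multipoles}\label{sec:pert}

We fix $\kappa\in[9/10,1)$ and $L_0>0$, and assume $|L|\le L_0$. We also assume $\ell\ge\ell_0$ and $|v|\le v_0$, with $\ell_0$ large and $v_0$ small. These two numbers and the positive constants $c,C$ may depend on $\kappa$ and $L_0$, but not on $\ell,m,v,L$. We put $\mu=\max(|\xi|,|\zeta|)$.

\subsection{The Riccati equation}
If $\chi$ solves \eqref{Hill}, then $y=\chi'/(\la\chi)$ solves $y^2+\la^{-1}y'=q$. On functions of $(\xi,\zeta)$ the derivative acts as $-\xi\partial_\xi+2\zeta\partial_\zeta$.

\begin{lemma}\label{ric}
There are a small $\rho>0$, independent of $\ell$, and polynomials $y_\pm=\pm(1+p_\pm(\xi,\zeta))$ such that, for $\mu\le\rho$,
\[
|p_\pm|\le\frac{\mu}{20\rho},\qquad
|y_\pm^2+\la^{-1}y_\pm'-q|\le(\mu/\rho)^{\kappa\la}.
\]
For $\mu\le\rho/4$ we have uniformly
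\begin{equation}\label{WKB}
y_\pm=\pm\sqrt{q_0}-\frac{(\log q_0)'}{4\la}+O(\la^{-2}).
\end{equation}
\end{lemma}
\begin{proof}
We work in the Banach algebra of series $\sum p_{jk}\xi^j\zeta^k$ without constant term, with norm $\sum|p_{jk}|\rho^{j+k}$. Choose $\rho$ so small that $\|q-1\|\le(1-\kappa)^2/2$. Let $\Pi$ be the projection onto the terms with $j+k\le\kappa\la$, and consider
\[
(2\pm\la^{-1}d/dz)\,p=\Pi(q-1-p^2).
\]
On the range of $\Pi$ the operator on the left is diagonal. Its eigenvalues are $2\pm(2k-j)/\la\ge2(1-\kappa)$. So the equation defines a contraction of the ball of radius $(1-\kappa)/2$, and we let $p_\pm$ be the fixed point. The error in the Riccati equation is $(1-\Pi)(p_\pm^2-q+1)$. It has norm at most $1$ and contains only terms of degree greater than $\kappa\la$. This gives the two inequalities.

For $\mu\le\rho/2$ the error is exponentially small in $\la$ and $y_\pm'$ is bounded, so $y_\pm=\pm\sqrt{q_0}+O(\la^{-1})$. By Cauchy's inequality, $y_\pm'=\pm(\sqrt{q_0})'+O(\la^{-1})$ for $\mu\le\rho/4$. Substituting this in the Riccati equation gives \eqref{WKB}.
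\end{proof}

\subsection{Regularization}
Replacing the logarithmic derivatives of $\psi$ and $u$ in \eqref{hlm} by $\la y_+$ and $\la y_-$, we obtain
\begin{equation}\label{R}
R_\lm(v)=2v^2w_\lm K\,\frac{(d_0+d_1y_+)(d_0+d_1y_-)}{y_+-y_-}\bigg|_{z=z_0}.
\end{equation}
This function is holomorphic in the fixed disc $|v|\le v_0$.

\begin{prop}\label{reg}
Uniformly in $|v|\le v_0$, we have $\sum_mR_\lm(v)=B(v)+O(\la^{-2})$.
\end{prop}
\begin{proof}
By \eqref{WKB}, $y_++y_-=O(\la^{-1})$, $y_+y_-=-q_0+O(\la^{-2})$ and $y_+-y_-=2\sqrt{q_0}+O(\la^{-2})$. By \eqref{Kd}, $R_\lm/w_\lm$ therefore equals
\[
\frac{2\Gamma x(1-x-2\sigma x)^2}{\sqrt{f_0-\sigma x}}\quad\text{(even)},\qquad
-4\Gamma x^2\sqrt{f_0-\sigma x}\quad\text{(odd)},
\]
up to $O(\la^{-2})$. These functions are holomorphic and bounded for $|\sigma|\le2$. By Lemma \ref{sph}, the sums over $m$ may be replaced, with error $O(\la^{-2})$, by averages over $\sigma=\sin^2\theta$ with weights $1$ and $2(1-\sigma)$. The identity
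\[
(1-x-2\sigma x)^2-4x(1-\sigma)(f_0-\sigma x)=(1-3x)^2
\]
shows that the two averages add up to $B$.
\end{proof}

\subsection{The resonances}
We introduce the variables
\[
s=v^{-6},\qquad t=\frac{\omega^2}\la=\frac{4m^2}{\la s}.
\]
Let $\delta(t)$ be the mean value of $\la p_+$ over a period $[z,z+2\pi i]$. Only powers of $\xi^2\zeta=t/(16\la)$ survive the averaging, so $\delta$ is a real polynomial in $t$.

The coefficient of $\xi^2\zeta$ in $\sqrt{q_0}$ is $-15$, and $(\log q_0)'$ has mean zero. Applying Cauchy's inequality to the error in \eqref{WKB}, we find
\begin{equation}\label{delta}
\delta(t)=-\frac{15}{16}t+\frac{c_1t^2}{\la}+O(|t|\la^{-2})\qquad(|t|\le2)
\end{equation}
with a real constant $c_1$. Thus $\delta$ is univalent for $|t|\le1$. It takes the value $-1/2$ at a real point $t_\ell=8/15+c_2/\la+O(\la^{-2})$. We put
\begin{equation}\label{sl}
s_\lm=\frac{4m^2}{\la t_\ell},\qquad s_\ell=s_{\ell\ell}=\frac{15}2\la+c_3+O(\la^{-1}).
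\end{equation}
In particular,
\begin{equation}\label{sep}
|s_\ell-s_{\ell'}|\ge7|\ell-\ell'|,\qquad s_\ell-s_\lm\ge7(\ell-m)\quad(1\le m\le\ell).
\end{equation}

In the region $|t|\le1$ of the $v$-plane, we call the components of $\{|\delta+1/2|<\la^{-2}\}$ the \emph{positive holes}, and those of $\{|\delta-1/2|<\la^{-2}\}$ the \emph{negative holes}. On them $s=s_\lm+O(1)$ and $s=-s_\lm+O(1)$, respectively. For $m\ne0$ there are six positive holes, one about each of the points
\[
v_{\lm k}=s_\lm^{-1/6}e^{\pi ik/3}\qquad(k=0,\dots,5).
\]
Let $V_\lm$ be the disc $|v|^6\le1/(5\la)$ with all holes removed. On this disc $|t|\le4/5$.

\section{Large order behaviour}

We put $E_\lm=H_\lm-R_\lm$. The two propositions below are proved in section \ref{sec:proof}.

\begin{prop}\label{rem}
{\rm(i)} For $0<v\le v_0$ we have $|h_\lm-R_\lm|\le C^\la v^{2\kappa\la}$.

{\rm(ii)} The function $E_\lm$ continues holomorphically to $v\in V_\lm$, $|L|\le L_0$, and there $|E_\lm|\le C^\la|v|^{2\kappa\la}$.
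\end{prop}

\begin{prop}\label{pole}
Suppose that the hole $U$ about $v_{\lm k}$ lies in $|v|^6\le1/(5\la)$. There is a number $\gamma_{\lm k}$, independent of $L$ and of the sign of $m$, such that
\[
\frac1{2\pi i}\oint_{\partial U}E_\lm F\,\frac{dv}v
=(1-v_{\lm k}e^{-L})\,\gamma_{\lm k}F(v_{\lm k})+O\bigl(C^\la\la^{-\la/2}\max_{\overline U}|F|\bigr)
\]
for every $F$ holomorphic on $\overline U$. With $A_\ell=\max_k|\gamma_{\ell\ell k}|$ we have
\[
|\gamma_{\lm k}|\le CA_\ell,\qquad C^{-\la}\la^{-\la/3}\le A_\ell\le C^\la\la^{-\la/3}.
\]
\end{prop}

\subsection{The upper bound}
By Propositions \ref{mode} and \ref{reg}, the function
\[
G=\sum_{\ell<\ell_0}\Bigl(\sum_mH_\lm-B\Bigr)+\sum_{\ell\ge\ell_0}\Bigl(\sum_mR_\lm-B\Bigr)
\]
is holomorphic in a disc about $v=0$, uniformly for $|L|\le L_0$. By Proposition \ref{rem}(ii), $E_\lm$ vanishes at $0$ to order at least $2\kappa\la$. So \eqref{Pn} converges, $P_n$ is a polynomial, and
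\begin{equation}\label{dec}
P_n=[v^n]G+\sum_{\ell_0\le\ell\le n}\sum_m[v^n]E_\lm .
\end{equation}

\begin{thm}\label{asym}
The sum \eqref{modesum} converges for small $v>0$, and for every $N$
\[
h(v)=\sum_{n\le N}P_n(\log v)v^n+o(v^N)\qquad(v\to+0).
\]
Moreover $|P_n(L)|^{6/n}\le\bigl(\frac{15}{4e}+o(1)\bigr)\frac{n}{\log n}$, uniformly for bounded $L$.
\end{thm}
\begin{proof}
We have $h=G(v,\log v)+\sum_{\ell\ge\ell_0}\sum_m(h_\lm-R_\lm)$. By Proposition \ref{rem}(i), the terms with $\ell>N$ add up to $o(v^N)$. Proposition \ref{mode} applies to the finitely many others. This proves the first assertion.

On the disc $|v|^6\le2\kappa/(15\la)$ we have $|t|\le8\kappa/15$, so by \eqref{delta} this disc meets no hole. Cauchy's inequality gives
\begin{equation}\label{cauchy}
|[v^n]E_\lm|\le C^\la\la^{-\kappa\la/3}\Bigl(\frac{15\la}{2\kappa}\Bigr)^{n/6}.
\end{equation}
For $\la\le n/\log^2n$ this is at most $(Cn/\log^2n)^{n/6}$. For larger $\la$ we have $C^\la\la^{-\kappa\la/3}\le e^{-c_n\la}$ with $c_n\sim(\kappa/3)\log n$, and
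\[
\la^{n/6}e^{-c_n\la}\le(n/6ec_n)^{n/6}.
\]
The sum \eqref{dec} has $O(n^2)$ terms. This gives the bound with the constant $15/(4e\kappa^2)$. Since $P_n$ does not depend on $\kappa$, we may let $\kappa\to1$.
\end{proof}

\subsection{The lower bound}
In this subsection $\kappa=9/10$. For $j=0,\dots,5$ we consider
\[
\Phi_j(\eta,L)=\sum_{n\ge0}P_{6n+j}(L)\frac{\eta^n}{n!},
\]
which is entire by Theorem \ref{asym}.

For each $(\ell,|m|)$, at least one of the circles $|s|=5\la$ and $|s|=6\la$ is disjoint from the closures of the holes. We choose such a circle. Let $I$ be the set of $(\ell,m)$, with $\ell\ge\ell_0$ and $m\ge1$, for which this circle encloses the positive holes in the $v$-plane. By \eqref{sl}, $I$ contains all the pairs $(\ell,\ell)$. For $(\ell,m)\in I$ we put
\[
c^{(j)}_\lm=-2\sum_{k=0}^5(1-v_{\lm k}e^{-L})\,\gamma_{\lm k}\,v_{\lm k}^{-j}.
\]
Proposition \ref{pole} and Parseval's identity on $\mathbb Z/6\mathbb Z$ give
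\begin{equation}\label{cj}
|c^{(j)}_\lm|+|\partial_Lc^{(j)}_\lm|\le CA_\ell\la^{j/6},\qquad
\max_j\la^{-j/6}|c^{(j)}_{\ell\ell}|\ge cA_\ell .
\end{equation}

\begin{lemma}\label{borel}
Let $Y\ge1$. For $\Re\eta\ge1$ and $|\Im\eta|\le Y+1$,
\[
\Phi_j(\eta,L)=\sum_{(\ell,m)\in I}c^{(j)}_\lm e^{\eta s_\lm}+O\bigl(\exp(C_Ye^{20\Re\eta})\bigr).
\]
\end{lemma}
\begin{proof}
We insert \eqref{dec}. The proof of Theorem \ref{asym} bounds the sum of the absolute values of its terms, so the summations may be interchanged. The function $G$ contributes $O(e^{C|\eta|})$. The function $E_\lm$ contributes
\[
\frac1{2\pi i}\oint E_\lm v^{-j}e^{\eta s}\frac{dv}v
\]
over a small circle about $0$. We replace this contour by the chosen circle minus the boundaries of the holes it encloses. On all these curves $|s|\le8\la$.

By Proposition \ref{rem}, the circle and the negative holes contribute at most $C_Y^\la\la^{-3\la/10}e^{6\la\Re\eta}$. By Proposition \ref{pole}, the positive holes for $m$ and $-m$ together contribute $c_\lm^{(j)}e^{\eta s_\lm}$, with an error at most $C_Y^\la\la^{-\la/2}e^{8\la\Re\eta}$.

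Finally, $\sum_\la\la^{-p\la}Z^\la\le\exp(C_pZ^{1/p})$ for $p>0$ and $Z\ge1$. The two kinds of error thus produce the exponents $20$ and $16$.
\end{proof}

The terms of this sum might cancel for real $\eta$. We isolate one of them by averaging over $\Im\eta$.

\begin{lemma}\label{low}
Let $\theta<45/2$. There is $Y$ such that, for all large real $\eta_0$,
\[
\max_j\max_{|\eta|\le\eta_0+Y}|\Phi_j(\eta,L)|\ge\exp(e^{\theta\eta_0}).
\]
If $|L|\le L_0-1$, the same holds for $\Psi_j=(3-j-6\eta\partial_\eta-\partial_L)\Phi_j$.
\end{lemma}
\begin{proof}
We may assume $\theta>20$. Let $\mathcal M=\max_\ell A_\ell e^{\eta_0s_\ell}$ be attained at $\ell_*$, and write $\la_*$, $s_*$ for the corresponding values. By Proposition \ref{pole} and \eqref{sl},
\[
\log(A_\ell e^{\eta_0s_\ell})\ge\tfrac{15}2\la\eta_0-\tfrac13\la\log\la-C(\la+\eta_0).
\]
Choosing $\la=e^{\theta\eta_0}+O(1)$ shows that $\mathcal M\ge\exp(2e^{\theta\eta_0})$ for large $\eta_0$. By \eqref{cj} we can choose $j$ with
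\[
|c^{(j)}_{\ell_*\ell_*}|e^{\eta_0s_*}\ge c\mathcal M_*,\qquad \mathcal M_*:=\mathcal M\la_*^{j/6}.
\]

Fix $\varphi\in C_0^\infty(-1,1)$ with $\varphi\ge0$ and $\int\varphi=1$, and consider
\begin{equation}\label{avg}
\int\Phi_j(\eta_0+iY\vartheta,L)\,e^{-iY\vartheta s_*}\varphi(\vartheta)\,d\vartheta .
\end{equation}
We apply Lemma \ref{borel}. The term $(\ell_*,\ell_*)$ contributes at least $c\mathcal M_*$ in absolute value. Put $\Delta=s_\ell-s_\lm$. Since $\la/\la_*\le1+|\ell-\ell_*|$, the term $(\ell,m)$ contributes at most
\begin{equation}\label{term}
C\mathcal M_*\,(1+|\ell-\ell_*|)^2\,e^{-\eta_0\Delta}\,(1+Y|s_\lm-s_*|)^{-4}.
\end{equation}
Here $c$ and $C$ do not depend on $Y$ or $\eta_0$.

By \eqref{sep}, the terms with $m=\ell\ne\ell_*$ add up to at most $C\mathcal M_*Y^{-4}$. For $m<\ell$ we bound the last factor of \eqref{term} by $(1+\Delta)^4(1+|s_\ell-s_*|)^{-4}$. By \eqref{sep} again, these terms add up to at most $C\mathcal M_*e^{-\eta_0}$.

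We fix $Y$ large and then let $\eta_0\to\infty$. The error of Lemma \ref{borel} is $o(\mathcal M)$. Hence \eqref{avg} has absolute value at least $c\mathcal M_*/2$, which proves the first assertion.

For $\Psi_j$, the error in Lemma \ref{borel} may be differentiated by Cauchy's inequality. At $\eta=\eta_0+iY\vartheta$ the coefficient $c_\lm^{(j)}$ is replaced by
\[
-6\eta_0s_\lm c^{(j)}_\lm-6iY\vartheta s_\lm c^{(j)}_\lm+(3-j-\partial_L)c^{(j)}_\lm .
\]
On $I$ we have $5\la\le s_\lm\le8\la$. The preceding argument applies to the first summand with $\mathcal M_*$ replaced by $\eta_0\la_*\mathcal M_*$; the exponent $2$ in \eqref{term} allows for the extra factor $\la/\la_*$. The same upper bounds, with the kernels $\vartheta\varphi$ and $\varphi$, show that the other two summands contribute $O(Y\la_*\mathcal M_*)$. This is negligible as $\eta_0\to\infty$.
\end{proof}

We can now prove the main result.

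\begin{thm}\label{main}
The PN coefficients of $h$ satisfy \eqref{law} for every $L\in\mathbb C$. So do those of the redshift $\Delta U$, the effective-one-body potential $a$ and the binding energy $\mathcal E$. In particular, for every $v>0$ the terms of each of these series are unbounded.
\end{thm}
\begin{proof}
Take $L_0\ge|L|+1$. The upper bound is in Theorem \ref{asym}. Let $A$ be any number greater than the upper limit in \eqref{law}. Then
\[
|P_{6n+j}(L)|/n!\le C(6eA/\log n)^n\qquad(n\ge2).
\]
Let $\epsilon>0$. In the sum $\sum_{n\ge2}(Z/\log n)^n$, the terms with $\log n\ge(1+\epsilon)Z$ have a bounded sum. Each of the others is at most $(2Z)^n$ with $n\le e^{(1+\epsilon)Z}$. So the sum is at most $\exp(e^{(1+2\epsilon)Z})$ for large $Z$.

Taking $Z=6eA(\eta_0+Y)$ and comparing with Lemma \ref{low}, we get $6eA\ge45/2$. This is $A\ge15/(4e)$, and \eqref{law} follows.

Next let $g$ be holomorphic at $0$ with $g(0)\neq0$, and multiply $G$ and all $E_\lm$ by $g$. After increasing $\ell_0$, Propositions \ref{rem}(ii) and \ref{pole} remain true with $g(v_{\lm k})\gamma_{\lm k}$ in place of $\gamma_{\lm k}$. Hence all the coefficient estimates of this section hold for $gh$. By \eqref{obs} this covers $\Delta U$ and $a$, since adding a convergent series does not affect \eqref{law}.

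Finally, if $P_n$ are the coefficients of $\Gamma h$, those of $(3-v\,d/dv)(\Gamma h)$ are $(3-n)P_n-\partial_LP_n$. They satisfy the upper bound by Cauchy's inequality in $L$. Their generating functions are the $\Psi_j$, so Lemma \ref{low} gives the lower bound.
\end{proof}

\begin{rmk}
The theorem concerns the term of first order in the mass ratio, as defined by \eqref{modesum} and \eqref{obs}. We make no claim about the series at a fixed nonzero mass ratio. The theorem is also compatible with the good numerical performance of the known orders. The quantity $(15n/(4e\log n))^{1/6}$ grows very slowly, and exceeds the light-ring value $\sqrt3$ only from about $n=90$.
\end{rmk}

\section{Proof of Propositions \ref{rem} and \ref{pole}}\label{sec:proof}

In this section $F\lesssim F_1$ and $F=\tO(F_1)$ mean $|F|\le C^\la F_1$, and $F\approx F_1$ means that this holds in both directions. Powers of $\la$ are absorbed by this notation.

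Since $H_\lm$ is single-valued, we may assume $|\arg v|\le2\pi$. We therefore consider $|\arg\omega|\le7\pi$ and $|\omega|\le\epsilon_0\la$, with a small constant $\epsilon_0$. Define $a_1,a_2$ by
\[
e^{-a_1}=\rho,\qquad(|\omega|e^{a_2}/4\la)^2=\rho,
\]
and set
\[
\Sigma=\{a_1\le\Re z\le a_2,\ |\Im z|\le12\pi\},\qquad
\Theta=e^{-2\la a_2}\approx(|\omega|/\la)^{2\la}.
\]
For $\omega=0$ we take $a_2=\infty$ and $\Theta=0$. On $\Sigma$ we have $\mu\le\rho$ and $|q-1|\le\mu/(200\rho)$. The integral of $\mu$ along a horizontal segment of $\Sigma$ is bounded.

\subsection{The two solutions}
For a solution $\chi$ we put $\chi_\pm=\chi\pm\chi'/\la$ and $\|\chi\|=|\chi_+|+|\chi_-|$. Then
\begin{equation}\label{sys}
\chi_\pm'=\pm\la\chi_\pm\pm\tfrac\la2(q-1)(\chi_++\chi_-).
\end{equation}
Gronwall's inequality gives
\begin{equation}\label{gron}
\|\chi(z)\|\lesssim e^{\la|\Re(z-\tilde z)|}\|\chi(\tilde z)\|\qquad(z,\tilde z\in\Sigma).
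\end{equation}

Consider a segment of direction $e^{i\phi}$ on which $|q-1|<\cos\phi$. Where $|\chi_-|=|\chi_+|$, the derivative of $\log|\chi_-/\chi_+|$ along it is at most $-2\la(\cos\phi-|q-1|)<0$. So the inequality $|\chi_-|\le|\chi_+|$ is preserved in the forward direction. When it holds, $\log|\chi_+|$ increases at a rate at least $\la(\cos\phi-|q-1|)$. In the backward direction the same is true with $\chi_+$ and $\chi_-$ exchanged.

\begin{lemma}\label{grow}
Normalize $\|\psi(a_1)\|=\|u(a_1)\|=1$. Then on $\Sigma$
\begin{equation}\label{size}
\|\psi(z)\|\approx e^{\la\Re z},\qquad\|u(z)\|\approx e^{-\la\Re z}.
\end{equation}
Any two solutions with these properties satisfy $|W(\psi,u)|\approx1$.
\end{lemma}
\begin{proof}
On the polygon $-1\to i\to1\to a_1$ we have $|q-1|\le1/2$, if $\epsilon_0$ is small and $\ell$ is large. The continuation of $\psi$ through the upper half plane satisfies $\psi(-z)=c_0\psi(z)$ with $c_0\ne0$. Hence $\psi_\pm(-1)=c_0\psi_\mp(1)$.

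If $|\psi_-|\le|\psi_+|$ at $i$, then this also holds at $1$. Otherwise we move backward from $i$ and get $|\psi_+|\le|\psi_-|$ at $-1$, which is again $|\psi_-|\le|\psi_+|$ at $1$. In both cases the inequality persists up to $a_2$, and $\|\psi\|\gtrsim e^{\la z}$ on $[a_1,a_2]$.

On the line $\Im z=\pi/2-\arg\omega$, inequality \eqref{decay} says that $|u_+|<|u_-|$. So $\|u\|\lesssim e^{-\la\Re z}$ there. Together with \eqref{gron}, these bounds give \eqref{size}.

Clearly $W\lesssim1$. Write $u=c_*\psi+\chi$, with the Cauchy data of $\chi$ and $\psi$ orthogonal at $a_1$. Then $\|\chi(a_1)\|\approx|W|$, so $1\lesssim|c_*|+|W|$. Evaluating at $a_2$, or letting $z\to\infty$ if $\omega=0$, and using \eqref{gron}, we get $c_*\lesssim\Theta+|W|$. Thus $1\lesssim\Theta+|W|$. The constants are independent of $\epsilon_0$, so $|W|\gtrsim1$ when $\epsilon_0$ is small.
\end{proof}

\begin{lemma}\label{logder}
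There is $\mu_0>0$ such that, at the points of $\Sigma$ where $\mu\le\mu_0$,
\[
|\psi|\approx e^{\la\Re z},\quad|u|\approx e^{-\la\Re z},\quad
\frac{\psi'}{\psi}=\la y_++\tO(\mu^{\kappa\la}),\quad
\frac{u'}{u}=\la y_-+\tO(\mu^{\kappa\la}).
\]
\end{lemma}
\begin{proof}
Let $F_\pm=\exp(\la\int_{a_1}^zy_\pm)$. By Lemma \ref{ric}, $|F_\pm|\approx e^{\pm\la\Re z}$. Every solution satisfies
\[
\bigl(F_\pm(\chi'-\la y_\pm\chi)\bigr)'=-\la^2(y_\pm^2+\la^{-1}y_\pm'-q)F_\pm\chi .
\]

For $\chi=\psi$ we take the upper sign and integrate horizontally from the left edge of $\Sigma$. At distance $d$ to the left of $z$ we have $\mu\le\mu(z)e^{d}$. Hence the integral is $\tO(\mu(z)^{\kappa\la}e^{2\la\Re z})$. So is the boundary term $\tO(1)$, since $\mu\ge e^{-\Re z}$.

For $\chi=u$ we take the lower sign and integrate from the right edge. At distance $d$ to the right of $z$ we have $\mu\le\mu(z)e^{2d}$. As $\kappa<1$, the integral is $\tO(\mu(z)^{\kappa\la}e^{-2\la\Re z})$. So is the boundary term $\tO(\Theta)$, since $\Theta=(|\zeta|/\rho)^\la e^{-2\la\Re z}$.

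Thus $\psi'-\la y_+\psi\lesssim\mu^{\kappa\la}e^{\la\Re z}$ and $u'-\la y_-u\lesssim\mu^{\kappa\la}e^{-\la\Re z}$. For small $\mu$ the lemma now follows from \eqref{size}.
\end{proof}

At $z_0$ we have $\mu\le C|v|^2$. Comparing \eqref{hlm} with \eqref{R}, we obtain
\begin{equation}\label{hR}
h_\lm-R_\lm\lesssim|v|^{2\kappa\la}\qquad(0<|v|\le v_0,\ |\arg v|\le2\pi),
\end{equation}
and $h_\lm$ is holomorphic in this sector. This proves Proposition \ref{rem}(i). It also proves (ii) for $m=0$, where $H_{\ell0}=h_{\ell0}$.

\subsection{The monodromy matrix}
From now on $0<|t|\le4/5$ and $\varepsilon=\la^{-\kappa\la/3}$. Note that $\tO(\varepsilon)$ tends to $0$ as $\ell\to\infty$. We write
\[
T\psi=T_{11}\psi+T_{21}u,\qquad Tu=T_{12}\psi+T_{22}u .
\]

\begin{lemma}\label{mon}
We have $T_{21}\lesssim1$, $T_{12}\lesssim\Theta$, and
\[
T_{11}=e^{2\pi i\delta}+\tO(|t|^2\varepsilon),\qquad T_{22}=e^{-2\pi i\delta}+\tO(|t|^2\varepsilon).
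\]
If $\omega=\sqrt{\la t_\ell}$ and $\arg\omega=0$, then $|T_{12}|\approx\Theta$.
\end{lemma}
\begin{proof}
For the first two bounds, evaluate $T_{21}=W(\psi,T\psi)/W$ at $a_1$ and $T_{12}=W(Tu,u)/W$ at $a_2$.

Let $z_*$ be the real point where $|\xi|=|\zeta|$. There $\mu^3=|t|/(16\la)$, so $\mu^{\kappa\la}\le|t|^2\varepsilon$. Integrating $\psi'/\psi$ from $z_*$ to $z_*+2\pi i$ and using $e^{2\pi i\la}=-1$, we get
\[
T_{11}+T_{21}\frac{u(z_*)}{\psi(z_*)}=e^{2\pi i\delta}+\tO(|t|^2\varepsilon).
\]
Since $u(z_*)/\psi(z_*)\lesssim\mu^{2\la}$, this gives $T_{11}$. Then $\det T=1$ gives $T_{22}$.

Now let $\omega=\sqrt{\la t_\ell}>0$, and consider the solution $u^*(z)=\overline{u(\bar z)}$. On the ray $\arg r=-\pi$, formula \eqref{Jost} gives the asymptotics of both $Tu$ and $u^*$. It yields $W(Tu,u^*)=e^{-2\pi\omega}W(u,u^*)$, that is,
\[
T_{12}W(\psi,u^*)=(e^{-2\pi\omega}-T_{22})W(u,u^*).
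\]
Here $W(\psi,u^*)\lesssim1$, and $T_{22}=-1+o(1)$ because $\delta=-1/2$. Since $\|u(a_2)\|^2\approx\Theta$, it remains to show that $\|u(a_2)\|^2\lesssim|W(u,u^*)|$.

This inequality is homogeneous, so we may use the normalization \eqref{Jost}, for which $|W(u,u^*)|=2\omega$. By \eqref{RW}, the function
\[
J(r)=\omega^2|X_{\rm up}|^2+|f\,dX_{\rm up}/dr|^2
\]
satisfies $|dJ/dr|\le\la^2J/(\omega r^2)$ and $J(\infty)=2\omega^2$. At $z=a_2$ the radius is comparable to $\la/\omega$, so $J\le2\omega^2e^{C\la}$ there. As $\omega$ is comparable to $\sqrt\la$, the inequality follows.
\end{proof}

\subsection{Proof of Proposition \ref{rem}(ii)}
On $V_\lm$ we have $|\sin2\pi\delta|\ge c|t|\la^{-2}$ by \eqref{delta}. By Lemma \ref{mon} and Rouch\'e's theorem, the equation $2\cos2\pi\tilde\delta=\operatorname{tr}T$ has a unique solution $\tilde\delta=\delta+\tO(|t|\varepsilon)$, and this solution is holomorphic in $t$. The formulas
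\[
S=\tilde\delta\,\frac{T-\cos2\pi\tilde\delta}{i\sin2\pi\tilde\delta},\qquad
e^{\tau S}=\cosh\tau\tilde\delta+\frac{\sinh\tau\tilde\delta}{i\sin2\pi\tilde\delta}\,(T-\cos2\pi\tilde\delta)
\]
continue $S$ and its exponential from a neighbourhood of $v=0$ to $V_\lm$. The identity $e^{2\pi iS}=T$ persists, so the continuation of $H_\lm$ is single-valued.

Since $|t|\le4\la|v|^6\le4/5$, we have $|\tau t|\le C\log\la$. Thus $e^{\pm2\tau\tilde\delta}$ is bounded by a power of $\la$. In the basis $(\psi,u)$, the diagonal entries of $e^{\tau S}$ are therefore $e^{\pm\tau\delta}(1+\tO(\varepsilon))$. Its off-diagonal entries are those of $T$ multiplied by $\tO(1+|\tau|)$. The same holds with $-2\tau$ in place of $\tau$.

Consequently the solutions in \eqref{twist} are nonzero multiples of $\psi+b_1u$ and $u+b_2\psi$, where
\[
b_1\lesssim1+|\tau|,\qquad b_2\lesssim(1+|\tau|)\Theta,\qquad\Theta\lesssim|v|^{6\la}.
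\]
In particular $|b_1b_2|<1/2$. So $H_\lm$ is holomorphic on $V_\lm$, and
\begin{equation}\label{Hh}
H_\lm-h_\lm=-2\la v^2w_\lm K\,
\frac{b_2(D\psi)^2+b_1(Du)^2+2b_1b_2\,D\psi\,Du}{(1-b_1b_2)W}.
\end{equation}

By \eqref{size}, $D\psi\lesssim|v|^{-2\la}$ and $Du\lesssim|v|^{2\la}$. Up to a factor $(1+|\tau|)^2$, which is absorbed by $v^2$, the three terms of the numerator are $\tO(|v|^{2\la})$, $\tO(|v|^{4\la})$ and $\tO(|v|^{6\la})$. With \eqref{hR}, this completes the proof. \qed

\subsection{Proof of Proposition \ref{pole}}
On $\overline U$ the number $|v|^6$ is comparable to $1/\la$, and $\Theta\approx\la^{-\la}$. On $\partial U$ the formula for $e^{\tau S}$ gives
\[
b_2=T_{12}\frac{e^{2\tau\delta}-1}{2i\sin2\pi\delta}+\tO(\Theta\varepsilon).
\]
Hence, by \eqref{Hh},
\[
E_\lm=(h_\lm-R_\lm)+i\la v^2w_\lm K\,\Omega\,\frac{e^{2\tau\delta}-1}{\sin2\pi\delta}+\tO(\la^{-\la/2}),
\]
where
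\[
\Omega=\frac{T_{12}(D\psi)^2}{W}=\frac{W(Tu,u)(D\psi)^2}{W(\psi,u)^2}.
\]
The quantity $\Omega$ is independent of the normalizations. Both $\Omega$ and $h_\lm-R_\lm$ are holomorphic on $\overline U$.

The only zero of $\sin2\pi\delta$ in $U$ is the simple zero $v_{\lm k}$. There $e^{2\tau\delta}=ve^{-L}$ and $v\partial_v\sin2\pi\delta=-12\pi t_\ell\dot\delta(t_\ell)$, with $\dot\delta=d\delta/dt$. The residue theorem gives the required formula, with the constant
\begin{equation}\label{gam}
\frac{i\la v^2w_\lm K\,\Omega}{12\pi t_\ell\dot\delta(t_\ell)}\bigg|_{v=v_{\lm k}} .
\end{equation}

At all the points $v_{\lm k}$, for both signs of $m$, we have $\omega^2=\la t_\ell$. So the equation and $T$ are the same at all of them; only the pair of solutions depends on $\arg\omega$. We show that the choice of the pair does not matter.

Let $(\psi,u)$ be the pair for $\arg\omega=0$. By Lemma \ref{grow}, and by evaluating Wronskians at $a_1$ and $a_2$, any of the other pairs is proportional to $(\psi+\beta_1u,\ u+\beta_2\psi)$ with $\beta_1\lesssim1$ and $\beta_2\lesssim\Theta$. Passing to this pair changes $D\psi$ by $\tO(|v|^{2\la})$ and $W$ by $\tO(\Theta)$. It changes $W(Tu,u)$ by
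\[
\beta_2(T_{11}-T_{22})W-\beta_2^2T_{21}W\lesssim\Theta\varepsilon,
\]
where we used Lemma \ref{mon} with $\delta=-1/2$. Thus $\Omega$ changes by $\tO(\la^{-\la/2})$.

We may therefore define $\gamma_{\lm k}$ by \eqref{gam} with the one fixed pair $(\psi,u)$. Then
\[
\gamma_{\lm k}=N_\ell\,w_\lm\bigl(v^2K(D\psi)^2\bigr)\big|_{v=v_{\lm k}},
\]
where $N_\ell$ depends only on $\ell$, and $|N_\ell|\approx\Theta$ by Lemma \ref{mon}. This expression is even in $m$ and independent of $L$.

For $m=\ell$, \eqref{Kd} gives $K\to2$, $d_0\to1$ and $d_1\to0$. By Lemma \ref{logder},
\[
|D\psi|^2=(1+o(1))|\psi(z_0)|^2\approx\la^{2\la/3}.
\]
Hence $A_\ell\approx\la^{-\la/3}$.

For general $m$, the point $v_{\lm k}$ lies on the same ray as $v_{\ell\ell k}$, and $1\le|v_{\lm k}/v_{\ell\ell k}|\le C$. Between these two points, $\psi'/\psi=\la(1+o(1))$ at $z_0(v)$, and $v\,dz_0/dv=-2+o(1)$. So $|\psi(z_0(v))|$ decreases as $|v|$ increases. The functions $K,d_0,d_1$ are bounded, and $w_\lm\le Cw_{\ell\ell}$ by Lemma \ref{sph}. Therefore $|\gamma_{\lm k}|\le C|\gamma_{\ell\ell k}|\le CA_\ell$. \qed

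\appendix
\section{Spherical harmonics on the equator}

At $\theta=\pi/2$ we set
\[
w^+_\lm=\frac{4\pi|Y_\lm|^2}{2\ell+1},\qquad
w^-_\lm=\frac{8\pi|\partial_\theta Y_\lm|^2}{\ell(\ell+1)(2\ell+1)},\qquad
w_\lm=w^+_\lm+w^-_\lm .
\]
The weight $w^+_\lm$ vanishes for odd $\ell+m$, and $w^-_\lm$ vanishes for even $\ell+m$. The addition theorem gives
\begin{equation}\label{add}
\sum_mw^+_\lm e^{im\phi}=\mathsf P_\ell(\cos\phi),\qquad
\sum_mw^-_\lm e^{im\phi}=\frac{2\mathsf P_\ell'(\cos\phi)}{\ell(\ell+1)},
\end{equation}
where $\mathsf P_\ell$ is the Legendre polynomial. In particular $\sum_mw^\pm_\lm=1$.

\begin{lemma}\label{sph}
We have $w_\lm\le Cw_{\ell\ell}$. If $F$ is holomorphic and $|F|\le1$ on $|\sigma|\le2$, then
\[
\sum_mw^\pm_\lm F(m^2/\la^2)=\int_0^{2\pi}F(\sin^2\theta)\,\varrho_\pm(\theta)\frac{d\theta}{2\pi}+O(\la^{-2})
\]
uniformly in $F$, where $\varrho_+=1$ and $\varrho_-=2\cos^2\theta$.
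\end{lemma}
\begin{proof}
Let $g_k=4^{-k}\binom{2k}k$, which is comparable to $(1+k)^{-1/2}$. From \eqref{add} and the generating functions of $\mathsf P_\ell$ and $\mathsf P'_\ell$, the nonzero weights are
\[
w^+_\lm=g_{\frac{\ell+m}2}\,g_{\frac{\ell-m}2},\qquad
w^-_\lm=\frac{2(\ell^2-m^2)}{\ell(\ell+1)}\,g_{\frac{\ell+m-1}2}\,g_{\frac{\ell-m-1}2}.
\]
These are at most $C\la^{-1/2}$, while $w_{\ell\ell}=g_\ell$. This proves the first assertion.

Let $e_k$ $(|k|\le\ell)$ be the spherical harmonics of degree $\ell$ taken about the axis through the point $(\pi/2,0)$. With suitable phases, $\mathsf J=-i\la^{-1}\partial_\phi$ is in this basis a Jacobi matrix with zero diagonal and off-diagonal entries $\frac12(1-(k+\frac12)^2/\la^2)^{1/2}$.

Evaluation at $(\pi/2,0)$ is represented by a multiple of $e^+=e_0$. The derivatives $\partial_\phi$ and $\partial_\theta$ at this point are represented by orthogonal vectors in the span of $e_{\pm1}$. The first is proportional to $\mathsf Je_0$, so the second is proportional to $e^-=(e_1-e_{-1})/\sqrt2$. Hence
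\[
\sum_mw^\pm_\lm(m/\la)^{2n}=\langle\mathsf J^{2n}e^\pm,e^\pm\rangle .
\]

Extend $\mathsf J$ by zero to $\ell^2(\mathbb Z)$. The right side involves only entries with $|k|\le2n+2$, and these differ from $1/2$ by $O(n^2\la^{-2})$. Since $\|\mathsf J\|\le1$, replacing them by $1/2$ causes an error $O(n^3\la^{-2})$. By Fourier series, the resulting number is $\int\sin^{2n}\theta\,\varrho_\pm\,d\theta/2\pi$. The $n$-th Taylor coefficient of $F$ is at most $2^{-n}$, so we may sum over $n$.
\end{proof}

\end{document}
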